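\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\D}{\mathcal D}
\newcommand{\F}{\mathcal F}
\newcommand{\X}{\mathcal X}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\dv}{div}
\title{Nonlinear coercivity and transverse orbital stability of line solitary water waves with strong surface tension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
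In this paper, we prove that small line solitary water waves with Bond number $\beta>1/3$ are orbitally stable under three-dimensional irrotational perturbations of every transverse period below a critical value. This value is sharp: the waves are linearly unstable for every larger period. The stability estimate is linear in the initial energy distance. It holds for the whole lifespan of the solution and requires no a priori bound on the free surface, which may overturn. The obstacle is that a perturbation of small energy can contain steep fronts, thin jets and air pockets, for which the energy has no Taylor expansion. We show that, up to a negligible error, the increment of the action is its Hessian at a regularized perturbation plus nonnegative defects. The result extends to line solitary waves of any amplitude that satisfy the two-dimensional energy criterion.
\end{abstract}

\section{Introduction}
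In the energy method of Benjamin \cite{Ben} and Grillakis, Shatah and Strauss \cite{GSS}, a solitary wave is stable because it locally minimizes the energy at fixed momentum. Two difficulties arise when this method is applied to a line solitary wave on a three-dimensional fluid. First, bending or modulating the crest may lower the energy. Second, the energy gives too little control of the fluid domain to justify a second-order expansion. We treat both for capillary-gravity waves on water of finite depth.

Let $X=(x,y)\in M:=\R\times(\R/L\mathbb Z)$. The fluid occupies a region $\Omega(t)$ between the bed $z=-1$ and a free surface $\Sigma(t)$ with outward normal $\nu$ and normal velocity $\mathcal V$. In a frame moving with unit speed, the velocity potential satisfies
\begin{equation}\label{eq:ww}
\begin{gathered}
\Delta\phi=0\ \text{ in }\Omega(t),\qquad \phi_z=0\ \text{ on }z=-1,\\
\mathcal V=(\nabla\phi-e_x)\cdot\nu,\qquad
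\phi_t-\phi_x+\tfrac12|\nabla\phi|^2+\alpha z+\beta\dv_\Sigma\nu=0\ \text{ on }\Sigma(t).
\end{gathered}
\end{equation}
Here $\alpha>0$ is the inverse square of the Froude number and $\beta>0$ is the Bond number. The flow conserves the energy and the impulse
\begin{align*}
E&=\frac12\int_\Omega|\nabla\phi|^2+\alpha\int_{z>-1}z\,(\one_\Omega-\one_{\{z<0\}})+\beta\int_\Sigma(1-\nu_z)\,dS,\\
P&=\int_\Sigma z\,(\nu_z\phi_x-\nu_x\phi_z)\,dS;
\end{align*}
see \cite{BO}. For a graph $z=\eta(X)$ one has $P=\int\eta\,\partial_x[\phi(X,\eta)]\,dX$. Steady solutions are critical points of the action $\A:=E-P$. For $\beta>1/3$ and $\alpha=1+\eps^2$, Amick and Kirchg\"assner \cite{AK} constructed steady solutions $(\Omega_*,\phi_*)$, independent of $y$, whose surface $\Sigma_*$ is the graph of
\[
\eta_*(x)\approx-\eps^2\sech^2\frac{\eps x}{2\sqrt\tau},\qquad \tau:=\beta-\frac13 .
\]

We measure perturbations by their energy. Let $N(x)$ be the upward unit normal of $\Sigma_*$, extend $\phi_*$ smoothly above $\Sigma_*$ as in Section~\ref{sec:prelim}, and set
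\begin{equation}\label{eq:D}
\D(\Omega,\phi):=\int_\Omega|\nabla\phi-\nabla\phi_*|^2+\int_\Sigma|\nu-N|^2\,dS+\int_{\Omega\triangle\Omega_*}|z-\eta_*(x)|.
\end{equation}
For a graph, the last term equals $\frac12\norm{\eta-\eta_*}_2^2$, and the middle one is comparable to the integral of $\min\{|\nabla(\eta-\eta_*)|,|\nabla(\eta-\eta_*)|^2\}$. The orbital distance $d(\Omega,\phi)$ is the infimum of $\D^{1/2}$ over all $x$-translates of $(\Omega,\phi)$. \emph{Smallness of $\D$ bounds neither the slope nor the height of the surface, and it gives no uniform Poincar\'e or trace inequality in $\Omega$.}

The stability of these waves has been studied from several sides. Mielke \cite{Mi} proved orbital stability under perturbations independent of $y$, provided that the surface remains a graph whose height, slope and distance from the bed obey fixed bounds. Buffoni \cite{Bu} obtained conditional stability by constrained minimization. Conditional results for fully localized three-dimensional waves are due to Buffoni, Groves, Sun and Wahl\'en \cite{BGSW} and to Gui, Lai, Liu, Wei and Yang \cite{GLLWY}. The known three-dimensional results for the line waves concern instability. Bridges \cite{Br}, Groves, Haragus and Sun \cite{GHS1} and Pego and Sun \cite{PS} found unstable transverse modes, and \cite{GHS2} constructs steady modulated waves bifurcating at a critical period. Rousset and Tzvetkov \cite{RT1} proved nonlinear instability on $\R^2$; see also \cite{MRT} and the unstable manifolds of Shatah and Zeng \cite{SZ}. For the KP-I model, Rousset and Tzvetkov \cite{RT2} showed that the line soliton is stable when the transverse period is below the critical one, and Yamazaki \cite{Ya} treated the critical period. To our knowledge, the corresponding stability statement for the full system \eqref{eq:ww} has remained open, even in conditional form. We prove it for every period below the critical one, with no a priori bound.

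The proof has three steps.

\emph{Step 1}. On perturbations of transverse wave number $k$, the Hessian of $\A$ is $Q_0+k^2R$, where $Q_0$ is the two-dimensional Hessian and $R>0$. The critical period is $L_*=2\pi/k_*$, where $k_*^2=\sup(-Q_0/R)$. For $L<L_*$ the full Hessian $Q$ is coercive under two linear constraints.

\emph{Step 2}. We expand the action exactly. With $\psi=\phi-\phi_*$, its increment is a positive combination of the three terms of \eqref{eq:D}, plus the coupling term $\int_\Sigma\psi\,J\cdot\nu\,dS$ and two terms of lower order. Here $J$ is the steady velocity in the moving frame. The surface is not parametrized, and the area is not expanded in powers of the slope.

\emph{Step 3}. If $\D=r^2$, the part of $\Sigma$ that is not a gently sloping graph has area $O(r^2)$. This is the order of the energy itself, so that part cannot be discarded. We show that it contributes $o(r^2)$ to all terms of indefinite sign. This yields a regular perturbation $V$ on the fixed domain $\Omega_*$ with
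\[
\A-\A_*=\tfrac12Q[V]+\tfrac12d_1+\tfrac\beta2d_2+\alpha d_3,\qquad d_1,d_2,d_3\geq0,
\]
up to errors that are small compared with $r^2$. The defects $d_i$ are the parts of the three terms of \eqref{eq:D} that $V$ does not capture.

The main theorem reads as follows. Solutions are understood as in Section~\ref{sec:prelim}.

\begin{theorem}\label{thm:main}
Let $\beta>1/3$ and $\alpha=1+\eps^2$. For all sufficiently small $\eps>0$, the Amick--Kirchg\"assner wave has a critical period
\begin{equation}\label{eq:Lstar}
L_*=\frac{8\pi}{\sqrt3}\,\frac{\sqrt{\beta-1/3}}{\eps^2}\,(1+o(1))\qquad(\eps\to0)
\end{equation}
with the following properties.
\begin{enumerate}
\item[\rm(i)] If $0<L<L_*$, there are $\rho,C>0$ such that every solution of \eqref{eq:ww} on an interval $[0,T)$, $T\leq\infty$, with $d(\Omega(0),\phi(0))<\rho$ satisfies
\[
\sup_{0\leq t<T}d(\Omega(t),\phi(t))\leq C\,d(\Omega(0),\phi(0)).
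\]
The constants depend only on the wave and on $L$.
\item[\rm(ii)] If $L>L_*$, the linearization of \eqref{eq:ww} at the wave has an exponentially growing solution of finite energy and period $L$ in $y$.
\end{enumerate}
\end{theorem}

Small amplitude is used only to verify a two-dimensional condition and to compute $L_*$.

\begin{theorem}\label{thm:general}
Let $\alpha,\beta>0$. For every line solitary wave that satisfies the two-dimensional coercivity condition \eqref{eq:C}, assertions {\rm(i)} and {\rm(ii)} hold with the period $L_*\in(0,\infty]$ defined in \eqref{eq:kstar}.
\end{theorem}

By even reflection, (i) also applies in a channel of width less than $L_*/2$, with vertical walls that the surface meets at a right angle. The new assertion is (i). For small waves, (ii) is essentially known from the works above, and we include a short proof to show that the two thresholds coincide. We do not prove global existence or nonlinear instability, and we leave open the case $L=L_*$, which for KP-I is decided only at sixth order \cite{Ya}.

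Several of our tools come from earlier work. Step 1 follows \cite{Mi,RT1,RT2}. Quantities like \eqref{eq:D} appear in the relative entropy of Fischer and Hensel \cite{FH}, and penalizing the constraint is standard \cite{MS}. The use of an exact nonnegative form of the derivative energy to bound a penalized functional below by the Hessian plus a defect is the concentration-coercivity technique of Deng, Li and Liu \cite{DLL} for the modified Camassa--Holm equation. Related passages from a positive second variation to strong local minimality are in \cite{AFM,FM,GM}. Our truncation about local medians adapts an idea of De Giorgi, Carriero and Leaci \cite{DCL}. What is new here is the control of the coupling between the potential and an arbitrary free surface.

Section~\ref{sec:prelim} describes the solutions and the solitary waves. Section~\ref{sec:linear} contains the linear theory. Section~\ref{sec:nonlinear}, the main part of the paper, proves nonlinear coercivity. Section~\ref{sec:proof} deduces the theorems.

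\section{Admissible solutions and solitary-wave identities}\label{sec:prelim}
A \emph{state} is a pair $(\Omega,\phi)$ with the following properties.
\begin{itemize}
\item The set $\Omega\subset M\times(-1,\infty)$ is open and bounded above. Its boundary is locally Lipschitz and consists of the bed and a surface $\Sigma$ at positive distance from the bed.
\item The function $\phi$ is single-valued and locally Lipschitz on $\overline\Omega$, with $\nabla\phi\in L^2(\Omega)$.
\item For large $|x|$, $\Sigma$ is the graph of a Lipschitz function $\eta$, and $\eta$, $\nabla\eta$ and $\partial_x[\phi(X,\eta)]$ are square integrable there.
\end{itemize}
These conditions are qualitative, and no constant below depends on them. Neither $\Omega$ nor $\Sigma$ has to be connected.

A \emph{solution} is a family of states satisfying \eqref{eq:ww} along which $E$ and $P$ are constant and $d$ is continuous. This includes classical solutions that are continuous in time in the Sobolev classes of the local Cauchy theory, for which see \cite{La}. The proof of (i) uses only the conservation laws and the continuity of $d$.

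A \emph{line solitary wave} is a smooth steady solution, independent of $y$, with $\Omega_*=\{-1<z<\eta_*(x)\}$, $\eta_*\not\equiv0$ and $\inf\eta_*>-1$, such that $\eta_*$, $\nabla\phi_*$ and all their derivatives decay exponentially in $x$. Its stream function $\Psi(x,z)$ is defined by
\[
J:=(\Psi_z,0,-\Psi_x)=\nabla\phi_*-e_x,\qquad \Psi=0\ \text{ on }\Sigma_*,\qquad\Psi=1\ \text{ on the bed}.
\]
We extend $\phi_*-\phi_*(x,-1)$ and $\Psi+z$ smoothly to $\{z\geq-1\}$, keeping the exponential decay of all derivatives and making them vanish for large $z$. Then $J=(\Psi_z,0,-\Psi_x)$ is bounded and divergence free everywhere. With $s:=z-\eta_*(x)$,
\begin{equation}\label{eq:Jerr}
|\nabla\phi_*-e_x-J|\leq C\min\{s_+,1\}.
\end{equation}
A different extension changes $\D$ by at most a bounded factor.

Let $(v,0,Z)$ be the value of $\nabla\phi_*$ on $\Sigma_*$, and define
\[
q=v-1,\qquad\gamma=(1+\eta_*'^2)^{1/2},\qquad\kappa=\dv N=-\gamma^{-3}\eta_*'',\qquad a=\alpha+qZ'.
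\]
The two boundary conditions become
\begin{equation}\label{eq:steady}
Z=q\eta_*',\qquad \tfrac12(q^2+Z^2-1)+\alpha\eta_*+\beta\kappa=0.
\end{equation}
Hence the bounded function $b:=\frac12|\nabla\phi_*|^2-\phi_{*x}+\alpha\eta_*+\beta\kappa$ vanishes on $\Sigma_*$, where $b_z=q\phi_{*xz}+Z\phi_{*zz}=qZ'$. Also $\Psi(x,\eta_*+s)=qs+O(s^2)$, and this expansion can be differentiated. Therefore
\begin{equation}\label{eq:taylor}
b=(a-\alpha)s+O(s^2),\qquad J_1=q+O(s),\qquad J_3-J_1\eta_*'=-q's+O(s^2).
\end{equation}

We use the existence theorem of \cite{AK} in the form given in \cite[Section 1.2]{RT1}.

\begin{proposition}\label{prop:AK}
Let $\beta>1/3$ and $\alpha=1+\eps^2$. For small $\eps>0$ there is a line solitary wave with $\eta_*(x)=\eps^2\Theta_\eps(\eps x/\sqrt\tau)$. Here $|\Theta_\eps^{(j)}(\theta)|\leq C_je^{-c|\theta|}$ for all $j\geq0$, uniformly in $\eps$, and $\Theta_\eps\to-W^2$ as $\eps\to0$, where $W(\theta)=\sech(\theta/2)$.
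\end{proposition}

The decay of $\nabla\phi_*$ inside the fluid follows from that of $\eta_*$ by the maximum principle and Schauder estimates, because $\Psi+z$ is harmonic with boundary values $0$ and $\eta_*$. For these waves, \eqref{eq:steady} gives $q=-\gamma^{-1}(1-2\alpha\eta_*-2\beta\kappa)^{1/2}$. Consequently
\begin{equation}\label{eq:small}
v=\eta_*+O(\eps^4e^{-c\eps|x|}),\qquad q'=O(\eps^3),\qquad a-\frac{q^2}{1+\eta_*}=\eps^2+3\eta_*+O(\eps^4).
\end{equation}

For a state we write
\[
\psi=\phi-\phi_*,\qquad\chi=\one_\Omega-\one_{\Omega_*},\qquad h(X)=\int\chi(X,z)\,dz.
\]
The last term of \eqref{eq:D} is $\int\chi s$. Since $|\chi|\leq1$ and $\chi s\geq0$,
\begin{equation}\label{eq:bathtub}
\tfrac12h(X)^2\leq\int\chi s\,dz .
\end{equation}
We call the state \emph{compact} if, for large $\pm x$, $\chi=0$ and $\psi$ equals a constant $\psi_\pm$.

\begin{lemma}\label{lem:dense}
For every state there are compact states along which $E$, $P$, $\D$ and $h\in L^2(M)$ converge to their values at the given state.
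\end{lemma}

\begin{proof}
Let $\vartheta$ be smooth, with $\vartheta=1$ on $(-\infty,0]$ and $\vartheta=0$ on $[1,\infty)$. For large $n$, let $c_\pm$ be the mean of $\psi$ over $\Omega\cap\{n<\pm x<n+1\}$. On $\{\pm x>n\}$, replace $\psi$ by $c_\pm+\vartheta(|x|-n)(\psi-c_\pm)$ and $\eta-\eta_*$ by $\vartheta(|x|-n-1)(\eta-\eta_*)$. The sets over which we average are Lipschitz domains uniformly in $n$. By the Poincar\'e and trace inequalities, the contribution of $\{|x|>n\}$ to each quantity tends to zero, both before and after the modification.
\end{proof}

\section{Transverse spectral analysis and linear coercivity}\label{sec:linear}
\subsection{The Hessian and the critical period}
Let $\Pi=\{(x,z):-1<z<\eta_*(x)\}$. Let $\X_0$ be the space of pairs $V=(\zeta,\psi)$, with $\zeta$ defined on $\R$ and $\psi$ on $\Pi$, for which
\[
\norm V^2:=\norm\zeta_{H^1}^2+\norm{\nabla\psi}_2^2<\infty .
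\]
Write $\psi(x,z)=u(x,\sigma)$, where $\sigma=(1+z)/H$ and $H=1+\eta_*$. The formula
\begin{equation}\label{eq:pair}
\{f,\psi\}:=\int_\R f\,\partial_x[\psi(x,\eta_*)]\,dx=\int_\R\int_0^1(fu_x-\sigma f'u_\sigma)\,d\sigma\,dx
\end{equation}
defines a pairing bounded by $C\norm f_{H^1}\norm{\nabla\psi}_2$. Set
\begin{gather*}
Q_0[V]=\int_\Pi|\nabla\psi|^2+\int_\R(\beta\gamma^{-3}\zeta_x^2+a\zeta^2)+2\{q\zeta,\psi\},\\
R[V]=\int_\Pi\psi^2+\beta\int_\R\gamma^{-1}\zeta^2,\qquad \ell_0(V)=\int_\R v\zeta+\{\eta_*,\psi\}.
\end{gather*}
Thus $Q_0$ is the two-dimensional Hessian of $\A$, and $\ell_0$ is the differential of $P$. The hypothesis of Theorem~\ref{thm:general} is that, for some $c>0$,
\begin{equation}\label{eq:C}
Q_0[V]\geq c\norm V^2\quad\text{for all }V\in\X_0\text{ with }\ell_0(V)=\int_\R\zeta\eta_*'=0 .
\end{equation}

If $R[V]<\infty$, the trace inequality gives $|\{q\zeta,\psi\}|\leq C\norm\zeta_{H^1}\norm\psi_2^{1/2}\norm\psi_{H^1}^{1/2}$. Hence
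\begin{equation}\label{eq:garding}
Q_0[V]\geq c\norm V^2-CR[V].
\end{equation}
We may therefore define
\begin{equation}\label{eq:kstar}
k_*:=\min\{k\geq0:\ Q_0[V]+k^2R[V]\geq0\text{ whenever }R[V]<\infty\},\qquad L_*:=2\pi/k_* .
\end{equation}
A convex combination of \eqref{eq:garding} and the inequality $Q_0\geq-k_*^2R$ shows that
\begin{equation}\label{eq:above}
Q_0[V]+k^2R[V]\geq c_k\norm V^2\qquad(k>k_*).
\end{equation}

The first assertion of the next proposition is due to Mielke \cite{Mi}; see also \cite{MRT}. We prove it together with the asymptotics of $k_*$.

\begin{proposition}\label{prop:kdv}
For small $\eps$, the waves of Proposition~\ref{prop:AK} satisfy \eqref{eq:C}. Moreover $\tau\eps^{-4}k_*^2\to3/16$ as $\eps\to0$.
\end{proposition}

\begin{proof}
Put $f=q\zeta$, $g_1=u_x+f/H$, $g_2=u_\sigma-\sigma f'$, and
\[
\norm V_\eps^2=\norm{g_1}_2^2+\norm{g_2}_2^2+\tau\norm{\zeta'}_2^2+\eps^2\norm\zeta_2^2 .
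\]
For fixed $\eps$ this is equivalent to $\norm V^2$. By \eqref{eq:small},
\begin{equation}\label{eq:ux}
\norm{u_x-\zeta}_2+\norm{u_\sigma}_2\leq C\norm V_\eps,\qquad\norm{f'+\zeta'}_2\leq C\eps^2\norm V_\eps ,
\end{equation}
uniformly in $\eps$. Since $H=1+O(\eps^2)$ and $H'=O(\eps^3)$,
\[
\int_\Pi|\nabla\psi|^2=\iint\Big[H\Big(u_x-\frac{\sigma H'}Hu_\sigma\Big)^2+\frac{u_\sigma^2}H\Big]=\iint(Hu_x^2+u_\sigma^2)+O(\eps^2)\norm V_\eps^2 .
\]
We use \eqref{eq:pair} and complete the squares:
\[
Q_0[V]=\iint(Hg_1^2+g_2^2)+\int\Big[\beta\gamma^{-3}\zeta'^2-\frac13f'^2+\Big(a-\frac{q^2}H\Big)\zeta^2\Big]+O(\eps^2)\norm V_\eps^2 .
\]
Let $\theta=\eps x/\sqrt\tau$ and $\zeta(x)=\eps^{-1/2}\tau^{-1/4}\hat\zeta(\theta)$, so that $\tau\norm{\zeta'}_2^2+\eps^2\norm\zeta_2^2=\norm{\hat\zeta}_{H^1}^2$. Then \eqref{eq:small} and \eqref{eq:ux} give
\begin{align}
Q_0[V]&=\norm{g_1}_2^2+\norm{g_2}_2^2+\ip{\mathcal L\hat\zeta}{\hat\zeta}+o(1)\norm V_\eps^2,\qquad\mathcal L:=-\partial_\theta^2+1-3W^2,\label{eq:limit}\\
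\ell_0(V)&=2\eps^{1/2}\tau^{1/4}\ip{\Theta_\eps}{\hat\zeta}+O(\eps^{3/2})\norm V_\eps .\notag
\end{align}
The operator $\mathcal L$ is the Hessian at the KdV soliton. It has exactly one negative eigenvalue, and it is coercive in $H^1$ on the $L^2$-orthogonal complement of $W^2$ and $(W^2)'$; see \cite[Lemma 2.1]{RT2}. The constraints in \eqref{eq:C} make the products of $\hat\zeta$ with these two functions $o(1)\norm V_\eps$. So \eqref{eq:limit} implies \eqref{eq:C}.

Next, $W''=\frac14(W-2W^3)$, $\mathcal LW=\frac34W-\frac52W^3$ and $\mathcal LW^3=-\frac54W^3$. Hence $\mathcal LW''=\frac3{16}W$, and $W'$ is an eigenfunction of $-\partial_\theta\mathcal L\partial_\theta$ with eigenvalue $-3/16$. This operator has at most one negative direction, because $\mathcal L$ has only one. We recover the KP-I threshold of \cite{APS}:
\begin{equation}\label{eq:KP}
\ip{\mathcal LU'}{U'}\geq-\tfrac3{16}\norm U_2^2\quad(U\in H^2(\R)),\quad\text{with equality for }U=W'.
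\end{equation}

Take $u_0(x)=\eps^{-3/2}\tau^{1/4}W'(\theta)$, $\zeta=u_0'$ and $u=u_0-\frac12\sigma^2u_0''$. Then $\hat\zeta=W''$, $\norm{g_1}_2+\norm{g_2}_2=O(\eps)$ and $R[V]=(1+o(1))\tau\eps^{-4}\norm{W'}_2^2$. By \eqref{eq:limit} and \eqref{eq:KP}, $\liminf\tau\eps^{-4}k_*^2\geq3/16$.

For the opposite bound, suppose that $\Lambda>3/16$ and that, along a sequence $\eps\to0$, there are $V$ with $\norm V_\eps=1$ and $Q_0[V]+\Lambda\eps^4\tau^{-1}R[V]<0$. Write $\int_0^1u\,d\sigma=\eps^{-3/2}\tau^{1/4}\hat u(\theta)$. Then $\norm{\hat u'-\hat\zeta}_2\leq C\eps$ by \eqref{eq:ux}, and \eqref{eq:limit} gives
\[
1-3\int W^2\hat\zeta^2+(\Lambda-o(1))\norm{\hat u}_2^2\leq o(1).
\]
Along a subsequence, $\hat u\rightharpoonup U$ in $L^2$ and $\hat\zeta\rightharpoonup U'$ in $H^1$, with $\norm{U'}_{H^1}\leq1$. Since $W$ decays, $\int W^2\hat\zeta^2\to\int W^2U'^2$. Thus $U\neq0$ and $\ip{\mathcal LU'}{U'}+\Lambda\norm U_2^2\leq0$, contrary to \eqref{eq:KP}.
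\end{proof}

\subsection{Penalized coercivity and growing modes}
From now on we fix a line solitary wave satisfying \eqref{eq:C}. Let $\X$ be the space of pairs $V=(\zeta,\psi)$ with $\norm V_\X^2:=\norm\zeta_{H^1(M)}^2+\norm{\nabla\psi}_{L^2(\Omega_*)}^2<\infty$. Define
\[
Q[V]=\int_0^L\big(Q_0[V]+R[\partial_yV]\big)\,dy,\qquad\ell(V)=\int_0^L\ell_0(V)\,dy .
\]
With $\Gamma[p]:=\gamma^{-3}p_1^2+\gamma^{-1}p_2^2$, this means
\begin{equation}\label{eq:Q}
Q[V]=\int_{\Omega_*}|\nabla\psi|^2+\int_M\Big(\beta\Gamma[\nabla\zeta]+a\zeta^2+2q\zeta\,\partial_x[\psi(X,\eta_*)]\Big)\,dX.
\end{equation}
Below, $\ip\cdot\cdot$ is the inner product of $L^2(M)$.

\begin{proposition}\label{prop:penalized}
If $L<L_*$, there are $K,c_0>0$ such that
\[
\tfrac12Q[V]+\tfrac K2\ell(V)^2+\tfrac K2\ip\zeta{\eta_*'}^2\geq c_0\norm V_\X^2\qquad(V\in\X).
\]
\end{proposition}

\begin{proof}
Write $V=\overline V+V^\perp$, where $\overline V$ is the mean in $y$. This splitting is orthogonal for $Q$ and for the norm. The two linear functionals depend only on $\overline V$. Choose $k\in(k_*,2\pi/L)$. Wirtinger's inequality and \eqref{eq:above} give
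\[
Q[V^\perp]\geq\int_0^L\Big(Q_0[V^\perp]+k^2R[V^\perp]+\Big(1-\frac{k^2L^2}{4\pi^2}\Big)R[\partial_yV^\perp]\Big)dy\geq c\norm{V^\perp}_\X^2 .
\]
Together with \eqref{eq:C}, this shows that $Q$ is coercive on the common kernel of the two functionals. A general $V$ is the sum of an element of this kernel and an element of norm at most $C(|\ell(V)|+|\ip\zeta{\eta_*'}|)$. Since $Q$ is bounded, the claim follows for large $K$.
\end{proof}

The next proof is a special case of Pontryagin's theorem on forms with one negative direction.

\begin{proposition}\label{prop:unstable}
If $0<k<k_*$, the linearized system has a nonzero solution $e^{t/\vartheta}V\cos ky$ with $\vartheta>0$ and $V\in H^1(\R)\times H^1(\Pi)$.
\end{proposition}

\begin{proof}
Let $\mathcal Z$ consist of the $(\zeta,\psi)\in H^1(\R)\times H^1(\Pi)$ with $\Delta\psi=k^2\psi$ in $\Pi$ and $\psi_z=0$ on the bed. Such a $\psi$ is determined by its trace on the surface, which is an arbitrary element of $H^{1/2}(\R)$. Put $Q_k=Q_0+k^2R$. For perturbations $V(t)\cos ky$, the linearized boundary conditions are
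\[
\zeta_t=\psi_z-\eta_*'\psi_x-(q\zeta)_x,\qquad
\psi_t=\beta(\gamma^{-3}\zeta_x)_x-(\beta k^2\gamma^{-1}+a)\zeta-q\,\partial_x[\psi(x,\eta_*)];
\]
see \cite[Section 2]{RT1}. Equivalently, $\omega(V_t,\cdot)=Q_k(V,\cdot)$ on $\mathcal Z$, where $\omega$ is the bounded nondegenerate skew form $\omega(V,\tilde V)=\int(\zeta\tilde\psi-\psi\tilde\zeta)|_{z=\eta_*}dx$.

The translation mode $V_*=(\eta_*',\phi_{*x})$ satisfies $\ell_0(V_*)=\int(v\eta_*)'=0$. Since $\phi_*$ is harmonic, $\int_\Pi\nabla\phi_{*x}\cdot\nabla\psi=-\{Z,\psi\}$. Differentiating \eqref{eq:steady}, we get
\[
Q_0(V_*,V)=\int(\beta\kappa'+a\eta_*'+qv')\zeta=0\qquad(V\in\X_0).
\]
Thus \eqref{eq:C} implies $Q_0\geq0$ on $\ker\ell_0$. By \eqref{eq:garding}, $Q_k$ is an equivalent inner product on $\mathcal Y=\mathcal Z\cap\ker\ell_0$.

As $k<k_*$, the form $Q_k$ takes a negative value. It does so on $\mathcal Z$, because elements of $\mathcal Z$ minimize $Q_k$ for given $\zeta$ and given trace of $\psi$. Subtracting the projection on $\mathcal Y$, we obtain a $Q_k$-orthogonal splitting $\mathcal Z=\R V_-\oplus\mathcal Y$ with $Q_k[V_-]=-1$.

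Define a bounded injective operator $\mathcal B$ on $\mathcal Z$ by $Q_k(\mathcal BV,\cdot)=\omega(V,\cdot)$. Since $\omega$ is skew, $V_1:=\mathcal BV_-$ lies in $\mathcal Y$, and $\mathcal BU=Q_k(V_1,U)V_-+\mathcal SU$ for $U\in\mathcal Y$, with $\mathcal S$ skew-adjoint on $\mathcal Y$. For $\vartheta>0$ let $U_\vartheta=(\vartheta-\mathcal S)^{-1}V_1$. Then
\[
\mathcal B(V_-+U_\vartheta)=\vartheta\big(Q_k[U_\vartheta]V_-+U_\vartheta\big),\qquad Q_k[U_\vartheta]\to0\quad(\vartheta\to\infty).
\]
If $Q_k[U_\vartheta]<1$ for all $\vartheta>0$, a weak limit as $\vartheta\to0$ would give a nonzero element of $\ker\mathcal B$. So $Q_k[U_\vartheta]=1$ for some $\vartheta>0$. Then $V=V_-+U_\vartheta$ satisfies $\mathcal BV=\vartheta V$, as required.
\end{proof}

\section{Nonlinear coercivity and concentration on the free surface}\label{sec:nonlinear}
Until Proposition~\ref{prop:coercive}, we consider compact states and write $\D=r^2$. We fix a small $\delta>0$ and assume $0<r\leq r_0(\delta)$, where $r_0(\delta)$ is decreased as needed. Constants $c,C$ and the symbol $O$ depend only on the wave and $L$, while $C_\delta$ may also depend on $\delta$. The symbol $o$ refers to $r\to0$ with $\delta$ fixed, uniformly in the state. For the standard facts on $BV$ functions that we use, see \cite{AFP}.

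\subsection{Exact expansion of the action}
\begin{proposition}\label{prop:exact}
Let $\A_*$ and $P_*$ be the values of $\A$ and $P$ at the wave. Then
\begin{align}
P-P_*&=\int\chi\phi_{*x}+\int_\Omega\psi_x-L(\psi_+-\psi_-),\label{eq:P}\\
\A-\A_*&=\frac12\int_\Omega|\nabla\psi|^2+\frac\beta2\int_\Sigma|\nu-N|^2\,dS+\alpha\int\chi s\notag\\
&\quad+\int_\Sigma\psi\,J\cdot\nu\,dS+\int\chi b+\int_\Omega(\nabla\phi_*-e_x-J)\cdot\nabla\psi.\label{eq:A}
\end{align}
\end{proposition}

\begin{proof}
The field $z(-f_z,0,f_x)$ has divergence $f_x$, and its flux through $\Sigma$ is $P(\Omega,f)$. Apply the divergence theorem with $f=\psi$ on $\Omega$, and with $f=\phi_*$ on $\Omega$ and $\Omega_*$. This gives \eqref{eq:P}. Lipschitz $\psi$ are covered by mollification, since $P$ involves only a tangential derivative.

Next, $1=\frac12|\nu-N|^2+N\cdot\nu$ and $\dv(N-e_z)=\kappa$. So the surface energy changes by $\frac\beta2\int_\Sigma|\nu-N|^2\,dS+\beta\int\chi\kappa$. The gravitational energy changes by $\alpha\int\chi(s+\eta_*)$. The kinetic energy changes by
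\[
\frac12\int_\Omega|\nabla\psi|^2+\int_\Omega\nabla\phi_*\cdot\nabla\psi+\frac12\int\chi|\nabla\phi_*|^2 .
\]
Finally, $J$ is tangent to the bed and has flux $-L$ through each cross-section of $\Omega_*$. Hence
\[
\int_\Omega J\cdot\nabla\psi+L(\psi_+-\psi_-)=\int_\Sigma\psi\,J\cdot\nu\,dS .
\]
Adding the three energies and subtracting \eqref{eq:P} gives \eqref{eq:A}.
\end{proof}

\subsection{Regularization of the surface and the potential}
We first separate the part of $\Sigma$ that is a small graph over $\Sigma_*$ from the rest.

\begin{lemma}\label{lem:surface}
There is a measurable partition $M=G\cup B$ with the following properties.
\begin{enumerate}
\item[\rm(a)] For $X\in G$, the vertical line through $X$ meets $\Sigma$ only at $z=\eta_*+h$. There $|h|<\sqrt r$ and $|\nu-N|\leq\delta$.
\item[\rm(b)] If $\Sigma_B$ is the part of $\Sigma$ above $B$, then
\[
|B|\leq|\Sigma_B|\leq C_\delta r^2,\qquad\int_Bh^2\leq C_\delta r^3,\qquad\int_{B\times\R}|\chi|\leq C_\delta r^{5/2}.
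\]
\item[\rm(c)] Define $p$ on $G$ by $\nu\,dS=(-\nabla\eta_*-p,1)\,dX$, and put $p=0$ on $B$. Then $|p|\leq C\delta$, $\norm p_2\leq Cr$, and $Dh=p\,dX+\mu$ with $|\mu|(M)\leq C_\delta r^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The set $\Sigma'=\{|\nu-N|>\delta\}$ has area at most $\delta^{-2}r^2$. Outside it, $\nu_z\geq c$. By the area formula, almost every vertical line meets $\Sigma$ in an odd number of points, at which $\nu_z$ is nonzero and alternates in sign. Let $G_0$ be the set of $X$ for which there is exactly one point, with $|\nu-N|\leq\delta$ there. For almost every $X\notin G_0$, at least a third of the points lie in $\Sigma'$. By the area formula again, the part of $\Sigma$ above $M\setminus G_0$ has area at most $C|\Sigma'|\leq C_\delta r^2$.

For $f\in C_c^\infty(M)$, the divergence theorem gives $\int_\Sigma f\nu_z\,dS=\int_Mf$ and
\[
\int_Mh\nabla f=\int_\Sigma f\,(\nu_X+\nu_z\nabla\eta_*)\,dS .
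\]
Above $G_0$ we have $|p|\leq C|\nu-N|$. Hence (c) holds for any $G\subset G_0$ with $|\Sigma_B|\leq C_\delta r^2$, and in particular for $G_0$.

Let $f=(|h|-\frac12\sqrt r)_+$. By \eqref{eq:bathtub}, $\norm h_2^2\leq2r^2$, so $|\{f>0\}|\leq8r$. The Sobolev inequality on $M$, the chain rule in $BV$ and (c) for $G_0$ give
\[
\norm f_2\leq C\big(|Df|(M)+\norm f_1\big)\leq C\int_{\{f>0\}}(|p|+|h|)+C_\delta r^2\leq C_\delta r^{3/2}.
\]
On $\{|h|\geq\sqrt r\}$ we have $|h|\leq2f$. So the integral of $h^2$ over this set is at most $C_\delta r^3$, and its measure is at most $C_\delta r^2$. Put $G=G_0\cap\{|h|<\sqrt r\}$. Then (a), (c) and the first two assertions of (b) follow.

It remains to estimate the volume of $\mathcal O=\{\chi\neq0,\ |s|>\sqrt r\}$. The boundary of this set lies in $\Sigma_B\cup\{X\in B,\ |s|=\sqrt r\}$, so its perimeter is at most $C_\delta r^2$. The Sobolev inequality on $M\times\R$ gives $|\mathcal O|^{2/3}\leq C_\delta r^2+C|\mathcal O|$. The last term can be absorbed, because $|\mathcal O|\leq r^{-1/2}\int\chi s\leq r^{3/2}$. Thus $|\mathcal O|\leq C_\delta r^3$, and
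\[
\int_{B\times\R}|\chi|\leq2\sqrt r\,|B|+|\mathcal O|\leq C_\delta r^{5/2}.\qedhere
\]
\end{proof}

The potential $\psi$ can be arbitrarily large on $\Sigma_B$, even after a local mean is subtracted. We therefore truncate it. Let $\mathcal T_t(f)=\max\{-t,\min\{f,t\}\}$ and $\lambda=r^{1/8}$.

\begin{lemma}\label{lem:potential}
There is a Lipschitz function $m(x)$, equal to $\psi_\pm$ for large $\pm x$, such that $w:=\mathcal T_\lambda(\psi-m)$ and $Y:=\Omega\cap\{|\psi-m|\geq\lambda\}$ satisfy
\[
\norm{m'}_2+\norm{m'}_\infty\leq Cr,\qquad\int_G\sup_zw^2\,dX\leq Cr^2,\qquad|Y|\leq Cr^{9/4}.
\]
In particular,
\begin{equation}\label{eq:rest}
\norm{\nabla(\psi-m-w)}_{L^1(\Omega)}\leq Cr^{17/8}=o(r^2).
\end{equation}
\end{lemma}

\begin{proof}
Let $\Omega^-=\{z>-1,\ s<-\sqrt r\}$, and let $\Omega_j=\Omega^-\cap\{|x-j|<1\}$ for $j\in\mathbb Z$. The $\Omega_j$ are uniformly bi-Lipschitz to one fixed domain. Put
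\[
r_j=\norm{\nabla\psi}_{L^2(\Omega\cap\Omega_j)},\qquad\sigma_j=|\Sigma\cap\Omega_j| .
\]
Then $\sum r_j^2\leq2r^2$. By Lemma~\ref{lem:surface}, $\sum\sigma_j\leq C_\delta r^2$ and $|\Omega^-\setminus\Omega|=o(r^2)$.

Let $m_j$ be a median of $\psi$ on $\Omega\cap\Omega_j$. For $t>0$, the function $f=\one_\Omega\mathcal T_t(\psi-m_j)$ belongs to $BV(\Omega_j)$ and has median zero. Its jumps lie on $\Sigma$ and have size at most $t$. Apply the $L^1$ Poincar\'e inequality to $|f|f$ and the $L^{3/2}$ Sobolev--Poincar\'e inequality to $|f|^3f$:
\[
\norm f_2^2\leq C(\norm f_2r_j+t^2\sigma_j),\qquad\norm f_6^4\leq C(\norm f_6^3r_j+t^4\sigma_j).
\]
It follows that
\begin{equation}\label{eq:cell}
\norm f_2^2\leq C(r_j^2+t^2\sigma_j),\qquad|\Omega\cap\Omega_j\cap\{|\psi-m_j|\geq t\}|\leq C(t^{-6}r_j^6+\sigma_j^{3/2}).
\end{equation}
The set $\Omega\cap\Omega_j\cap\Omega_{j+1}$ has measure at least $c$. If $t$ exceeds a large fixed multiple of $r_j+r_{j+1}$, this set is not covered by the two exceptional sets in \eqref{eq:cell}. Hence $|m_j-m_{j+1}|\leq C(r_j+r_{j+1})$.

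Let $m$ be the piecewise linear function with $m(j)=m_j$. The bounds on $m'$ follow, and $|m-m_j|\leq C(r_{j-1}+r_j+r_{j+1})\leq\lambda/2$ on $\Omega_j$. Summing \eqref{eq:cell} with $t=\lambda$ and with $t=\lambda/2$ gives
\[
\int_{\Omega\cap\Omega^-}w^2\leq Cr^2+C_\delta\lambda^2r^2\leq Cr^2,\qquad|Y\cap\Omega^-|\leq C_\delta r^3 .
\]

For $X\in G$, the vertical section $\Omega_X$ is an interval of bounded length that contains $\Omega^-_X$. Therefore
\[
\sup_zw^2\leq C\int_{\Omega_X^-}w^2\,dz+C\int_{\Omega_X}\psi_z^2\,dz,
\]
and integration over $G$ proves the second bound. So the points $X\in G$ whose vertical line meets $Y$ form a set of measure at most $Cr^2/\lambda^2$. Above $G$, the layer $\Omega\setminus\Omega^-$ has thickness at most $2\sqrt r$. Above $B$, it has volume at most $C_\delta r^{5/2}$. Thus
\[
|Y|\leq C_\delta r^3+Cr^{5/2}\lambda^{-2}+C_\delta r^{5/2}\leq Cr^{9/4}.
\]
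Finally, $\nabla(\psi-m-w)=\one_Y(\nabla\psi-m'e_x)$ almost everywhere, which gives \eqref{eq:rest}.
\end{proof}

Let $w^\sharp(X)=w(X,\eta_*+h)$ for $X\in G$, so that $\norm{w^\sharp}_{L^2(G)}\leq Cr$. We now smooth $h$ and $m+w$. It is important that their energies increase only by a small fraction of $r^2$.

\begin{lemma}\label{lem:smooth}
There is a smooth pair $V=(\zeta,\tilde\psi)\in\X$ such that $\norm{\zeta-h}_2\leq C\delta r$ and
\begin{equation}\label{eq:energies}
\int_M\Gamma[\nabla\zeta]\leq\int_\Sigma|\nu-N|^2\,dS+C\delta r^2,\qquad
\int_{\Omega_*}|\nabla\tilde\psi|^2\leq\int_\Omega|\nabla\psi|^2+C\delta r^2 .
\end{equation}
The function $\xi:=\tilde\psi(X,\eta_*)-m$ is Lipschitz and compactly supported, and
\begin{equation}\label{eq:xi}
|\xi|\leq2\lambda,\qquad\norm{\xi_x}_2\leq C\delta^{-1/2}r,\qquad\norm{\xi-w^\sharp}_{L^2(G)}\leq C\delta^{1/2}r .
\end{equation}
\end{lemma}

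\begin{proof}
Let $\varrho$ be a standard radial mollifier of radius $\delta$, in two or three variables. Suppose that $D\Phi=g+\mu'$ on the $\delta$-neighborhood of a set $\mathcal U$, where $g\in L^2$ and $\mu'$ is a measure of total variation $\norm{\mu'}$. Then $F=\varrho*\Phi-\Phi$ splits on $\mathcal U$ as $F_1+F_2$, with $\norm{F_1}_2\leq\delta\norm g_2$ and $\norm{F_2}_1\leq\delta\norm{\mu'}$. Multiplying by $F$ and integrating, we obtain
\begin{equation}\label{eq:moll}
\norm F_{L^2(\mathcal U)}^2\leq\delta^2\norm g_2^2+2\delta\norm F_{L^\infty(\mathcal U)}\norm{\mu'}.
\end{equation}

\emph{The surface.} Put $\zeta=\varrho*h$. Then $|\zeta|\leq C_\delta r$, so $\zeta-h=o(1)$ uniformly on $G$. Apply \eqref{eq:moll} on $G$ and Lemma~\ref{lem:surface}(b) on $B$. This gives $\norm{\zeta-h}_2\leq C\delta r$. Next, $\nabla\zeta=\varrho*p+\varrho*\mu$ and $\norm{\varrho*\mu}_2\leq C_\delta r^2$. The coefficients of $\Gamma$ are Lipschitz, so Jensen's inequality gives $\int\Gamma[\nabla\zeta]\leq\int\Gamma[p]+C\delta r^2$. Above $G$,
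\[
|\nu-N|^2\,dS=2\Big(\sqrt{1+|\nabla\eta_*+p|^2}-\gamma-\gamma^{-1}\eta_*'p_1\Big)dX=\big(\Gamma[p]+O(\delta|p|^2)\big)\,dX .
\]
The first inequality in \eqref{eq:energies} follows.

\emph{The potential.} Put $\Phi=m+\one_\Omega w$ on $\Omega^-$, and extend it evenly across the bed. In $\Omega^-$ we have $D\Phi=g+\mu'$. Here $g=\nabla\psi$ on $\Omega\setminus Y$, and $g=m'e_x$ on the rest of $\Omega^-$, which has measure $o(r^2)$. The measure $\mu'$ is the jump of $\one_\Omega w$ across $\Sigma_B$. Hence
\[
\norm g_{L^2(\Omega^-)}\leq\norm{\nabla\psi}_{L^2(\Omega)}+o(r),\qquad\norm{\mu'}\leq C_\delta\lambda r^2 .
\]
Let $\Xi(X,z)=(X,-1+(1-C_0\delta)(1+z))$ and $\mathcal U=\Xi(\Omega_*)$. We choose $C_0$, depending only on the wave, so that the $\delta$-neighborhood of $\overline{\mathcal U}$ lies in the doubled domain $\Omega^-$ when $\sqrt r\leq\delta$. Define $\tilde\psi=(\varrho*\Phi)\circ\Xi$. Jensen's inequality and evenness give $\norm{\varrho*g}_{L^2(\mathcal U)}\leq\norm g_{L^2(\Omega^-)}$. Also $\norm{\varrho*\mu'}_2=o(r)$ and $D\Xi=I+O(\delta)$. This proves the second inequality in \eqref{eq:energies}.

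\emph{The trace.} Let $z=\eta^\delta(x)$ be the upper boundary of $\mathcal U$, so that $m+\xi=(\varrho*\Phi)(X,\eta^\delta)$. Then $|\xi|\leq\lambda+\delta\norm{m'}_\infty\leq2\lambda$. The integral of any translate of $\varrho$ over the graph of $\eta^\delta$ is at most $C/\delta$. Since $|\varrho*g|^2\leq\varrho*|g|^2$, the $L^2$ norm of $\varrho*g$ on this graph is at most $C\delta^{-1/2}r$. That of $\varrho*\mu'$ is at most $C_\delta\norm{\mu'}=o(r)$. This proves the bound on $\xi_x$.

On $\mathcal U$, the function $F=\varrho*\Phi-\Phi$ satisfies $|F|\leq3\lambda$. So \eqref{eq:moll} gives $\norm F_{L^2(\mathcal U)}\leq C\delta r$. Above $G$ we have $\Phi=m+w$, and $F_z$ has $L^2$ norm at most $Cr$ on that part of $\mathcal U$. The one-dimensional trace inequality yields
\[
\int_GF(X,\eta^\delta)^2\,dX\leq C\int_{\mathcal U\cap(G\times\R)}(F^2+|FF_z|)\leq C\delta r^2 .
\]
On $G$ we have $\xi-w^\sharp=F(X,\eta^\delta)+w(X,\eta^\delta)-w^\sharp$. The vertical segment from $\eta^\delta$ to $\eta_*+h$ lies in $\overline\Omega$ and has length at most $C\delta$. Hence $|w(X,\eta^\delta)-w^\sharp|^2\leq C\delta\int_{\Omega_X}\psi_z^2\,dz$, and the last bound in \eqref{eq:xi} follows.
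\end{proof}

\subsection{The Hessian and the concentration defects}
For the pair $V$ of Lemma~\ref{lem:smooth}, define
\begin{gather*}
d_1=\int_\Omega|\nabla\psi|^2-\int_{\Omega_*}|\nabla\tilde\psi|^2,\qquad
d_2=\int_\Sigma|\nu-N|^2\,dS-\int_M\Gamma[\nabla\zeta],\\
d_3=\int\chi s-\frac12\int_M\zeta^2 .
\end{gather*}

\begin{theorem}\label{thm:defect}
The defects satisfy $d_i\geq-C\delta r^2$, and
\begin{align}
\A-\A_*&=\tfrac12Q[V]+\tfrac12d_1+\tfrac\beta2d_2+\alpha d_3+O(\delta^{1/2}r^2),\label{eq:mainA}\\
P-P_*&=\ell(V)+O(\delta^{1/2}r).\label{eq:mainP}
\end{align}
\end{theorem}

\begin{proof}
The lower bounds follow from Lemma~\ref{lem:smooth} and \eqref{eq:bathtub}. To prove \eqref{eq:mainA}, we compare the second line of \eqref{eq:A} with \eqref{eq:Q}.

By \eqref{eq:Jerr} and Lemma~\ref{lem:surface},
\[
\int_\Omega|\nabla\phi_*-e_x-J|^2\leq C\int_G|h|^3+C\int_{B\times\R}|\chi|=o(r^2).
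\]
So the last term of \eqref{eq:A} is $o(r^2)$. The same splitting and \eqref{eq:taylor} give
\begin{equation}\label{eq:b}
\int\chi b=\frac12\int_G(a-\alpha)h^2+o(r^2)=\frac12\int_M(a-\alpha)\zeta^2+O(\delta r^2).
\end{equation}

In the coupling term we write $\psi=m+w+(\psi-m-w)$. The third part contributes $o(r^2)$, by the divergence theorem and \eqref{eq:rest}. Since $J\cdot N=0$ on $\Sigma_*$, the first part contributes
\[
\int_\Sigma m\,J\cdot\nu\,dS=\int\chi J_1m'=\int_Mqhm'+O(r^3).
\]
The integral of $w\,J\cdot\nu$ over $\Sigma_B$ is at most $C\lambda|\Sigma_B|=o(r^2)$ in absolute value. Above $G$, \eqref{eq:taylor} gives
\[
J\cdot\nu\,dS=-\big(q'h+qp_1+O(\sqrt r\,(|h|+|p|))\big)\,dX .
\]
Consequently
\begin{equation}\label{eq:nonlin}
\int_\Sigma\psi\,J\cdot\nu\,dS=\int_Mqhm'-\int_Gw^\sharp(q'h+qp_1)+o(r^2).
\end{equation}

The corresponding term of $\frac12Q[V]$ is $\int q\zeta(m'+\xi_x)$. Replacing $\zeta$ by $h$ in it costs $O(\delta r\cdot\delta^{-1/2}r)$. By Lemma~\ref{lem:surface}(c),
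\[
\int_Mqh\,\xi_x=-\int_G\xi(q'h+qp_1)-\int_B\xi q'h-\int_Mq\xi\,d\mu_1 .
\]
The last two terms are $o(r^2)$, because $|\xi|\leq2\lambda$. We compare this with \eqref{eq:nonlin}, using \eqref{eq:xi} and $\norm{q'h+qp_1}_2\leq Cr$, and find
\[
\int_\Sigma\psi\,J\cdot\nu\,dS=\int_Mq\zeta\,\partial_x[\tilde\psi(X,\eta_*)]+O(\delta^{1/2}r^2).
\]
Together with \eqref{eq:b}, this proves \eqref{eq:mainA}.

We treat \eqref{eq:P} in the same way. Since $|\phi_{*x}-v|\leq C|s|$,
\[
\int\chi\phi_{*x}=\int_Mvh+O(r^2)=\int_Mv\zeta+O(\delta r).
\]
Moreover,
\begin{gather*}
\int_\Omega m'-L(\psi_+-\psi_-)=\int_M(\eta_*+h)m'=\int_M\eta_*m'+O(r^2),\\
\int_\Omega w_x=\int_\Sigma w\nu_x\,dS=-\int_Gw^\sharp(\eta_*'+p_1)+o(r^2)=-\int_M\xi\eta_*'+O(\delta^{1/2}r).
\end{gather*}
The remaining part of $\psi_x$ is controlled by \eqref{eq:rest}. Since $\ell(V)=\int v\zeta+\int\eta_*(m'+\xi_x)$, we obtain \eqref{eq:mainP}.
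\end{proof}

Now let $L<L_*$, take $K$ from Proposition~\ref{prop:penalized}, and define
\[
\F:=\A-\A_*+K(P-P_*)^2 .
\]
It is invariant under translations and constant along solutions.

\begin{proposition}\label{prop:coercive}
There are $r_1,c_1,C_1>0$ such that every state with $\D<r_1^2$ satisfies
\[
c_1\D-K\ip h{\eta_*'}^2\leq\F\leq C_1\D .
\]
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:dense}, it suffices to consider compact states. The case $r=0$ is trivial. By the definition of the defects,
\begin{equation}\label{eq:split}
r^2=\D_0+d_1+d_2+d_3,\qquad\D_0:=\int_{\Omega_*}|\nabla\tilde\psi|^2+\int_M\Big(\Gamma[\nabla\zeta]+\frac12\zeta^2\Big),
\end{equation}
and $c\norm V_\X^2\leq\D_0\leq\norm V_\X^2$. Since $-C\delta r^2\leq d_i\leq r^2$, we have $\norm V_\X\leq Cr$. The upper bound now follows from Theorem~\ref{thm:defect}.

By \eqref{eq:mainP} and Lemma~\ref{lem:smooth},
\[
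(P-P_*)^2+\ip h{\eta_*'}^2\geq\tfrac12\ell(V)^2+\tfrac12\ip\zeta{\eta_*'}^2-C\delta r^2 .
\]
Let $2c_1=\min\{c_0,\frac12,\frac\beta2,\alpha\}$. Then \eqref{eq:mainA}, Proposition~\ref{prop:penalized} and \eqref{eq:split} give
\[
\F+K\ip h{\eta_*'}^2\geq c_0\D_0+\tfrac12d_1+\tfrac\beta2d_2+\alpha d_3-C\delta^{1/2}r^2\geq(2c_1-C\delta^{1/2})r^2 .
\]
The constant $C$ does not depend on $\delta$. We fix $\delta$ with $C\delta^{1/2}\leq c_1$ and take $r_1=r_0(\delta)$.
\end{proof}

\section{Modulation and proof of transverse stability}\label{sec:proof}
The term $\ip h{\eta_*'}$ in Proposition~\ref{prop:coercive} is removed by a translation.

\begin{lemma}\label{lem:mod}
If a state has $r=\D^{1/2}$ sufficiently small, then one of its $x$-translates satisfies $\ip h{\eta_*'}=0$ and $\D\leq Cr^2$.
\end{lemma}

\begin{proof}
Translating the state by $-x_0$ replaces $h$ by $h(\cdot+x_0)+\eta_*(\cdot+x_0)-\eta_*$. The product of this function with $\eta_*'$ is continuous in $x_0$ and equals $x_0\ip{\eta_*'}{\eta_*'}+O(x_0^2+r)$. So it vanishes at some $x_0$ with $|x_0|\leq Cr$.

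To estimate the new value of $\D$, we keep the state and translate the wave by $x_0$. This changes $\nabla\phi_*$ and $N$ by at most $C|x_0|e^{-c|x|}$. We have
\[
\int_\Omega e^{-2c|x|}=\int_Me^{-2c|x|}(1+\eta_*+h)\leq C .
\]
Since $1\leq C\nu_z+C'|\nu-N|^2$ pointwise, we also have
\[
\int_\Sigma e^{-2c|x|}\,dS\leq C\int_Me^{-2c|x|}+C'r^2\leq C .
\]
Thus the first two terms of $\D$ are at most $C(r^2+x_0^2)$. With $f=\eta_*(\cdot-x_0)-\eta_*$, the third term becomes $\int\chi s-\ip hf+\frac12\norm f_2^2$, which obeys the same bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Assertion (ii) is Proposition~\ref{prop:unstable} with $k=2\pi/L$.

Let $L<L_*$, and consider a state with $d\leq\rho_1$, where $\rho_1>0$ is small. It has a translate with $\D^{1/2}\leq2\rho_1$. By Lemma~\ref{lem:mod}, it also has a translate with $\ip h{\eta_*'}=0$ and $\D\leq C\rho_1^2<r_1^2$. We apply the lower bound of Proposition~\ref{prop:coercive} to this translate, and the upper bound to translates that minimize $\D$ in the limit. Since $\F$ is translation invariant,
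\begin{equation}\label{eq:final}
c_1d^2\leq\F\leq C_1d^2\qquad\text{whenever }d\leq\rho_1 .
\end{equation}

Put $C_2=(C_1/c_1)^{1/2}$, which we may assume is at least $1$, and $\rho=\rho_1/(2C_2)$. Let $d(t)$ be the orbital distance along a solution with $d(0)<\rho$. As long as $d(t)\leq\rho_1$, conservation of $\F$ and \eqref{eq:final} give
\[
d(t)\leq C_2\,d(0)<\rho_1/2 .
\]
Since $d(t)$ is continuous, it never reaches $\rho_1$. So this estimate holds on all of $[0,T)$, which proves (i).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:kdv}, the wave satisfies \eqref{eq:C} for small $\eps$, and $k_*=\frac{\sqrt3}4\tau^{-1/2}\eps^2(1+o(1))$. This gives \eqref{eq:Lstar}, and Theorem~\ref{thm:general} gives (i) and (ii).
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AFM} E. Acerbi, N. Fusco, M. Morini, Minimality via second variation for a nonlocal isoperimetric problem, Comm. Math. Phys. 322 (2013), 515--557.
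\bibitem{APS} J. C. Alexander, R. L. Pego, R. L. Sachs, On the transverse instability of solitary waves in the Kadomtsev--Petviashvili equation, Phys. Lett. A 226 (1997), 187--192.
\bibitem{AFP} L. Ambrosio, N. Fusco, D. Pallara, Functions of Bounded Variation and Free Discontinuity Problems, Oxford University Press, 2000.
\bibitem{AK} C. J. Amick, K. Kirchg\"assner, A theory of solitary water-waves in the presence of surface tension, Arch. Ration. Mech. Anal. 105 (1989), 1--49.
\bibitem{Ben} T. B. Benjamin, The stability of solitary waves, Proc. Roy. Soc. London A 328 (1972), 153--183.
\bibitem{BO} T. B. Benjamin, P. J. Olver, Hamiltonian structure, symmetries and conservation laws for water waves, J. Fluid Mech. 125 (1982), 137--185.
\bibitem{Br} T. J. Bridges, Transverse instability of solitary-wave states of the water-wave problem, J. Fluid Mech. 439 (2001), 255--278.
\bibitem{Bu} B. Buffoni, Existence and conditional energetic stability of capillary-gravity solitary water waves by minimisation, Arch. Ration. Mech. Anal. 173 (2004), 25--68.
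\bibitem{BGSW} B. Buffoni, M. D. Groves, S.-M. Sun, E. Wahl\'en, Existence and conditional energetic stability of three-dimensional fully localised solitary gravity-capillary water waves, J. Differential Equations 254 (2013), 1006--1096.
\bibitem{DCL} E. De Giorgi, M. Carriero, A. Leaci, Existence theorem for a minimum problem with free discontinuity set, Arch. Ration. Mech. Anal. 108 (1989), 195--218.
\bibitem{DLL} X. Deng, J. Li, Z. Liu, Nonlinear coercivity and orbital stability of smooth solitary waves for the modified Camassa--Holm equation, arXiv preprint, October 2026.
\bibitem{FH} J. Fischer, S. Hensel, Weak-strong uniqueness for the Navier--Stokes equation for two fluids with surface tension, Arch. Ration. Mech. Anal. 236 (2020), 967--1087.
\bibitem{FM} N. Fusco, M. Morini, Equilibrium configurations of epitaxially strained elastic films: second order minimality conditions and qualitative properties of solutions, Arch. Ration. Mech. Anal. 203 (2012), 247--327.
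\bibitem{GM} Y. Grabovsky, T. Mengesha, Sufficient conditions for strong local minima: the case of $C^1$ extremals, Trans. Amer. Math. Soc. 361 (2009), 1495--1541.
\bibitem{GSS} M. Grillakis, J. Shatah, W. Strauss, Stability theory of solitary waves in the presence of symmetry, I, J. Funct. Anal. 74 (1987), 160--197.
\bibitem{GHS1} M. D. Groves, M. Haragus, S.-M. Sun, Transverse instability of gravity-capillary line solitary water waves, C. R. Acad. Sci. Paris S\'er. I 333 (2001), 421--426.
\bibitem{GHS2} M. D. Groves, M. Haragus, S.-M. Sun, A dimension-breaking phenomenon in the theory of steady gravity-capillary water waves, Philos. Trans. Roy. Soc. London A 360 (2002), 2189--2243.
\bibitem{GLLWY} C. Gui, S. Lai, Y. Liu, J. Wei, W. Yang, Stability of solitary capillary-gravity water waves in three dimensions, arXiv:2511.06629.
\bibitem{La} D. Lannes, The Water Waves Problem: Mathematical Analysis and Asymptotics, American Mathematical Society, 2013.
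\bibitem{MS} J. H. Maddocks, R. L. Sachs, On the stability of KdV multi-solitons, Comm. Pure Appl. Math. 46 (1993), 867--901.
\bibitem{Mi} A. Mielke, On the energetic stability of solitary water waves, Philos. Trans. Roy. Soc. London A 360 (2002), 2337--2358.
\bibitem{MRT} M. Ming, F. Rousset, N. Tzvetkov, Multi-solitons and related solutions for the water-waves system, SIAM J. Math. Anal. 47 (2015), 897--954.
\bibitem{PS} R. L. Pego, S.-M. Sun, On the transverse linear instability of solitary water waves with large surface tension, Proc. Roy. Soc. Edinburgh A 134 (2004), 733--752.
\bibitem{RT1} F. Rousset, N. Tzvetkov, Transverse instability of the line solitary water-waves, Invent. Math. 184 (2011), 257--388.
\bibitem{RT2} F. Rousset, N. Tzvetkov, Stability and instability of the KdV solitary wave under the KP-I flow, Comm. Math. Phys. 313 (2012), 155--173.
\bibitem{SZ} J. Shatah, C. Zeng, Invariant manifolds for capillary waves and a class of quasilinear PDEs, arXiv:2602.17844.
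\bibitem{Ya} Y. Yamazaki, Stability of the line soliton of the Kadomtsev--Petviashvili-I equation with the critical traveling speed, arXiv:1710.10115.
\end{thebibliography}
\end{document}
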